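\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\text{\rm Ric}}
\newcommand{\Sp}{\text{\rm Sp}}
\newcommand{\im}{\text{\rm Im}}

\begin{document}

\title[Inhomogeneous Einstein spheres]{Inhomogeneous Einstein spheres with positive intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
For every large $n$, we construct an inhomogeneous Einstein metric on $S^{4n+3}$ with $\Ric=(4n+2)g$ whose ninth intermediate Ricci curvature is positive and whose sectional curvature is at least $-\frac1n$.
\end{abstract}

\section{Introduction}

Let $S^{4n+3}$ be the unit sphere in $\mathbb{H}\oplus\mathbb{H}^n$. We write its points as $(\xi,\zeta)$, and we put $y=|\xi|^2$ and $z=1-y$. The group $\Sp(1)\times\Sp(n)$ acts on the left and $\Sp(1)$ acts on the right. The quotient by the right action is $\mathbb{HP}^n$. Let $h_0$ be its Fubini-Study metric, with sectional curvatures in $[1,4]$, and let
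\[\theta_0=\im(\bar\xi\,d\xi+\bar\zeta\cdot d\zeta)\]
be the Hopf connection. The round metric equals $h_0+|\theta_0|^2$. Jensen \cite{Jensen} found the second Einstein metric
\[g_J=h_0+t\,|\theta_0|^2,\qquad t=\frac{1}{2n+3},\]
which has positive sectional curvature. By a theorem of Ziller \cite{Ziller}, these are the only homogeneous Einstein metrics on $S^{4n+3}$ for $n>3$, up to scaling and isometry.

We identify a tangent two-plane with a decomposable bivector $\Xi$ of length $1$, and we denote its sectional curvature by $K(\Xi)$. A metric has positive $k$-th intermediate Ricci curvature, written $\Ric_k>0$, if
\[\sum_{i=1}^k K(e_0\wedge e_i)>0\]
for all orthonormal vectors $e_0,\hdots,e_k$. For $k=1$ this is positive sectional curvature, and the condition becomes weaker as $k$ grows. We study whether an Einstein metric with $\Ric_k>0$ has to be homogeneous when $k$ is fixed and the dimension is large.

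\begin{theorem}
\label{main}
There is a constant $C$ such that, for every sufficiently large $n$, the sphere $S^{4n+3}$ carries an Einstein metric $g$ which is invariant under $\Sp(1)\times\Sp(n)\times\Sp(1)$ and has the following properties.
\begin{itemize}
\item[(i)] We have $|g-g_J|\leq\frac Cn\,g_J$, and the Einstein constant differs from $4n+8$ by at most $\frac Cn$.
\item[(ii)] Every tangent space contains orthogonal subspaces $\mathscr{E}$ and $\mathscr{V}$, of dimensions $4$ and $3$, such that
\[K(\Xi)\geq\frac{1-2\,|\Xi_{\mathscr{E}\wedge\mathscr{V}}|^2}{2n}-\frac{C}{n^2}\]
for all two-planes $\Xi$. Here $\Xi_{\mathscr{E}\wedge\mathscr{V}}$ is the orthogonal projection of $\Xi$ to $\mathscr{E}\wedge\mathscr{V}$.
\item[(iii)] The sectional curvature is positive on $\{y\geq\frac13\}$. At each point of $\{y=0\}$, there is a two-plane with $K(\Xi)\leq-\frac{1}{2n}+\frac{C}{n^2}$.
\end{itemize}
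\end{theorem}

This gives a negative answer to the question above for every $k\geq9$, even on the standard sphere.

\begin{corollary}
\label{consequence}
For every sufficiently large $n$, there is an inhomogeneous Einstein metric on $S^{4n+3}$ with $\Ric=(4n+2)g$, $\Ric_9>0$, and $K\geq-\frac1n$.
\end{corollary}

In particular, there is no $\varepsilon>0$ such that all Einstein metrics on all spheres $S^d$ with $\Ric=(d-1)g$ and $K\geq-\varepsilon$ are homogeneous. The result stops short of $k=1$: by (iii), our metrics do have some negative sectional curvature. We do not decide whether a sphere can carry an inhomogeneous Einstein metric with $K>0$.

Compact Einstein manifolds are locally symmetric if they have nonnegative curvature operator \cite{Tachibana} or nonnegative isotropic curvature \cite{Brendle}, or if they are K\"ahler with $K\geq0$ \cite{Gray}. The preprint \cite{OpenAI} proves the same for $K>0$ in dimension $4$. On the other hand, Dearricott \cite{Dearricott1}, \cite{Dearricott2} obtained inhomogeneous Einstein metrics with $K>0$ in dimension $7$. Inhomogeneous Einstein metrics on spheres go back to B\"ohm \cite{Bohm} and to Boyer, Galicki, and Koll\'ar \cite{BGK}. For recent examples of cohomogeneity one, see \cite{BH}, \cite{Chi}, \cite{NW}, \cite{Wang}. To our knowledge, Corollary \ref{consequence} gives the first inhomogeneous Einstein metrics of unbounded dimension which satisfy $\Ric_k>0$ for a fixed $k$.

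We obtain $g$ by letting the radius of the Hopf fibers depend on $y$. For large $n$, this variation is almost an infinitesimal Einstein deformation of $g_J$. It is analogous to Koiso's deformations of $\mathbb{CP}^n\times S^2$, which are obstructed at second order \cite{Koiso}. Here, a cancellation makes the failure of the linearized equation so small that it balances the second order obstruction at amplitude $\frac1n$. As in Section 6 of \cite{Perelman}, the dimension serves as a large parameter.

\section{Proof of Theorem \ref{main}}

From now on, $n$ is large, and
\[m=4n-4,\qquad \eta=\frac1m,\qquad\text{so that}\qquad t=\frac{2}{m+10}=2\eta+O(\eta^2).\]
The letter $C$ stands for constants independent of $n$. A prime denotes the derivative with respect to $y$.

On $\{0<y<1\}$, define $\sigma=y^{-1}\,\im(\bar\xi\,d\xi)$ and $\tau=z^{-1}\,\im(\bar\zeta\cdot d\zeta)$. Let $\check g$ be the pull-back of the Fubini-Study metric of $\mathbb{HP}^{n-1}$ under $(\xi,\zeta)\mapsto[\zeta]$. We look for metrics of the form
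\begin{equation}
\label{ansatz}
g=h+w\,|\theta|^2,\quad h=\frac{dy^2}{4yzA}+z\,\check g+yzB\,|\sigma-\tau|^2,\quad\theta=p\,\sigma+(1-p)\,\tau.
\end{equation}
Here $A,B,w,p$ are smooth functions of $y\in[0,1]$ such that $A,B,w$ are positive and
\begin{equation}
\label{boundary}
A(1)=B(1)=1,\qquad A(0)B(0)=1,\qquad p(0)=0,\qquad p(1)=1.
\end{equation}
The choice $A=B=1$, $w=t$, $p=y$ gives $h=h_0$, $\theta=\theta_0$, and $g=g_J$.

\begin{lemma}
\label{smoothness}
The formula (\ref{ansatz}) defines a smooth metric on $S^{4n+3}$.
\end{lemma}

\textbf{Proof.}
The one-forms
\[\rho=yz(\sigma-\tau)=z\,\im(\bar\xi\,d\xi)-y\,\im(\bar\zeta\cdot d\zeta),\qquad\mu=z\,d\xi-\xi\,(\bar\zeta\cdot d\zeta)\]
are smooth on $S^{4n+3}$. Since $\bar\xi\mu=\frac12dy+\rho$, we have $\frac14dy^2+|\rho|^2=y\,|\mu|^2$. By (\ref{boundary}), the functions $a_1=(A^{-1}-1)/z$ and $a_2=(B-1)/z$ are smooth and agree at $y=0$. Therefore,
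\begin{equation}
\label{difference}
h-h_0=a_1\,|\mu|^2+\frac{a_2-a_1}{y}\,|\rho|^2,\qquad\theta-\theta_0=\frac{p-y}{yz}\,\rho
\end{equation}
are smooth. As $h\geq\min\{1,A^{-1},B\}\,h_0$, the tensor $g$ is positive definite. \\

To write down the Einstein equation, we put $S=p/y$ and $Q=(1-p)/z$. Note that $Q(0)=S(1)=1$, $p'(0)=S(0)$, and $p'(1)=Q(1)$. We define
\begin{align*}
\lambda&=m+8+4A(0)-6w(0),\\
D&=8zA(0)-2(m+8)y+12z\,(wQ^2-w(0))+y\,(12B-4A),\\
Z&=mQ^2+2S^2Q^2B^{-2}+2Ap'^2B^{-1},
\end{align*}
and we consider the operator $\mathscr{D}\psi=4yzA\,\psi''+D\,\psi'$. Finally, let
\begin{align*}
E_1&=2yzA'+6yzA\,(\log(Bw))'-(2m+4)\,y\,(A-1)-12y\,(B-1)\\
&\quad+8z\,(A-A(0))-12z\,(wQ^2-w(0)),\\
E_2&=\mathscr{D}\log B+\frac{D-4zA}{y}-\frac1z\Big(\frac{4}{yB}+2(m+6)yB-2(m+8)\Big)\\
&\quad+w\Big(\frac{8S^2Q^2}{B^2}+\frac{4Ap'^2}{B}-12Q^2\Big),\\
E_3&=\mathscr{D}p+4Ap'\Big(yz\Big(\log\frac wB\Big)'-1+2y\Big)+2myQB-\frac{4SQ(1-2p)}{B},\\
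E_4&=\mathscr{D}w-\frac{4yzA\,w'^2}{w}+2\lambda w-4-2Zw^2.
\end{align*}

At a point with $0<y<1$, we choose unit vectors $X,Y,U$ tangent to the level set of $y$, as follows. The vector $X$ satisfies $\sigma(X)=\tau(X)=0$. The vector $Y$ satisfies $\theta(Y)=0$ and $\check g(Y,Y)=0$. The vector $U$ is tangent to the Hopf fiber, and $\theta(U)$ is a positive multiple of $(\sigma-\tau)(Y)$. The isotropy group $\Sp(n-1)\times\Sp(1)$ acts on the tangent space of the level set as $\mathbb{H}^{n-1}\oplus\im\,\mathbb{H}\oplus\im\,\mathbb{H}$. Hence, an invariant symmetric two-tensor is determined by its values on $(X,X)$, $(Y,Y)$, $(U,U)$, $(Y,U)$, and its value in the normal direction.

\begin{lemma}
\label{ricci}
We have $E_1=2z\,(\Ric(X,X)-\lambda)$. If $E_1$ vanishes identically, then
\begin{align*}
E_2&=2\,(\Ric(X,X)-\Ric(Y,Y)),\\
E_3&=-2\sqrt{yzB/w}\;\Ric(Y,U),\\
E_4&=2w\,(\lambda-\Ric(U,U)).
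\end{align*}
\end{lemma}

\textbf{Proof.}
Put $b=\sqrt z$, $c=\sqrt{yzB}$, $r=\sqrt w$, and $q=1-p$. Each level set of $y$ is a Riemannian submersion over $\mathbb{HP}^{n-1}$ with totally geodesic fibers $S^3\times S^3$. Each of these fibers is a principal bundle over a three-sphere of radius $c$, with connection $\theta$ and curvature $-pq\,(\sigma-\tau)\wedge(\sigma-\tau)$. Two applications of O'Neill's formula (\cite{Besse}, 9.37) show that the level set has scalar curvature
\[\frac{m(m+8)}{b^2}-\frac{3m(c^2+wq^2)}{b^4}+\frac{6}{c^2}+\frac6w-\frac{6wp^2q^2}{c^4}.\]
The Ricci tensor $\Ric^\circ$ of the level set is minus the gradient of this function on the space of invariant metrics.

Let $s$ be the arclength parameter normal to the level sets, increasing with $y$. Let $W$ be the second fundamental form, and put $v=b^mc^3r^3$ and $H=\text{\rm tr}\,W=v_s/v$. The values of $W$ on $(X,X)$, $(Y,Y)$, $(U,U)$, $(Y,U)$ are $b_s/b$, $c_s/c$, $r_s/r$, and $\ell=rp_s/(2c)$. Moreover, $\nabla_sY=-\ell U$ and $\nabla_sU=\ell Y$. On tangential vectors, we have $\Ric=\Ric^\circ-\nabla_sW-HW$ (see \cite{EW}). This gives
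\begin{align*}
\Ric(X,X)&=\frac{m+8}{b^2}-\frac{6(c^2+wq^2)}{b^4}-\Delta\log b,\\
\Ric(Y,Y)&=\frac{2}{c^2}+\frac{mc^2}{b^4}-\frac{4wp^2q^2}{c^4}-\frac{wp_s^2}{2c^2}-\Delta\log c,\\
\Ric(U,U)&=\frac2w+\frac{mwq^2}{b^4}+\frac{2wp^2q^2}{c^4}+\frac{wp_s^2}{2c^2}-\Delta\log r,\\
\Ric(Y,U)&=-\frac{r}{2c}\Big(\Delta p+p_s\Big(\log\frac{w}{c^2}\Big)_s+\frac{2mqc^2}{b^4}-\frac{4pq(1-2p)}{c^2}\Big).
\end{align*}
Now $y_s^2=4yzA$, so $\Delta\psi=4yzA\,\psi''+(\Delta y)\,\psi'$ for every function $\psi$ of $y$, where
\[\Delta y=2yzA'+(8-16y-2my)A+6yzA\,(\log(Bw))'.\]
Comparing with the definition of $E_1$, we see that $\Delta y-D=E_1$. The first formula above reads
\[2z\,(\Ric(X,X)-\lambda)=\Delta y+4yA+2(m+8)-12yB-12zwQ^2-2\lambda z,\]
and the right hand side equals $\Delta y-D$ by the choice of $\lambda$. If $E_1=0$, then $\Delta=\mathscr{D}$ on functions of $y$, and the other three identities follow by substitution. \\

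\begin{lemma}
\label{vanishing}
The functions $E_1/(yz)$, $E_2/z$, and $E_3/(yz)$ are smooth on $[0,1]$.
\end{lemma}

\textbf{Proof.}
For $E_1$, this holds term by term. Next, observe that $D(0)=8A(0)$ and $D(1)=-(2m+8)$. The residue of $E_2$ at $y=0$ is $4A(0)-4/B(0)=0$.

The function $f\mapsto4/f+2(m+6)f-2(m+8)$ vanishes at $f=1$, and its derivative there is $2m+8$. Hence, the four terms in $E_2$ have the following limits as $y\to1$:
\[-(2m+8)B'(1),\qquad-(2m+8),\qquad(2m+8)(1+B'(1)),\qquad0.\]
Thus $E_2(1)=0$. Finally,
\[E_3(0)=\big(8A(0)-4A(0)-4/B(0)\big)\,S(0)=0\]
and $E_3(1)=(-(2m+8)+4+2m+4)\,Q(1)=0$. \\

We will solve the equation $E_2=0$ only up to a multiple of $z$. The next lemma shows that this is enough. It also supplies the equation in the normal direction, by the usual conservation law (cf. \cite{EW}).

\begin{lemma}
\label{bianchi}
Suppose that $|w'|\leq w$, that $E_1=E_3=E_4=0$, and that $E_2=2\delta z$ for some constant $\delta$. Then $\Ric=\lambda g$.
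\end{lemma}

\textbf{Proof.}
We keep the notation of the proof of Lemma \ref{ricci}. The tensor $T=\Ric-\lambda g$ satisfies $T(X,X)=T(U,U)=T(Y,U)=0$ and $T(Y,Y)=-\delta z$. Let $\kappa=T(\partial_s,\partial_s)$. The contracted Bianchi identity gives
\[\kappa_s+H\kappa+3\delta z\,\frac{c_s}{c}=\frac12\,(\kappa-3\delta z)_s.\]
Since $v^2=z^mc^6w^3$, this is equivalent to
\[\big(v^2(\kappa+3\delta z)\big)'=6\delta\,zv^2\Big(\log\frac vc\Big)'=\delta\,\Big(2z\,(v^2)'-mv^2+\frac{3zw'}{w}\,v^2\Big).\]
The function $\kappa$ is bounded, and $v$ vanishes at $y=0$ and $y=1$. Integration yields
\[\delta\int_0^1\Big(2-m+\frac{3zw'}{w}\Big)\,v^2\,dy=0.\]
The integrand is negative on $(0,1)$, so $\delta=0$. Then $v^2\kappa$ is constant, and therefore $\kappa=0$. \\

We now turn to the solution of the equations. For a real power series $\psi=\sum_j\psi_jy^j$, put
\begin{align*}
\|\psi\|_{\mathscr{A}}&=\sum_j4^j\,|\psi_j|,\\
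\|\psi\|_{\mathscr{Y}}&=\sum_j(1+\eta j)\,4^j\,|\psi_j|,\\
\|\psi\|_{\mathscr{X}}&=\sum_j(1+j)(1+\eta j)\,4^j\,|\psi_j|.
\end{align*}
The weights are submultiplicative, so these norms define Banach algebras $\mathscr{X}\subset\mathscr{Y}\subset\mathscr{A}$. We have
\begin{equation}
\label{derivatives}
\|\psi'\|_{\mathscr{A}}\leq\|\psi\|_{\mathscr{X}},\qquad\eta\,\|\psi''\|_{\mathscr{A}}\leq\|\psi\|_{\mathscr{X}},\qquad\eta\,\|\psi'\|_{\mathscr{A}}\leq\|\psi\|_{\mathscr{Y}}.
\end{equation}
If $\psi(0)=0$, then $\|\psi/y\|_{\mathscr{A}}\leq\|\psi\|_{\mathscr{A}}$. If $\psi(1)=0$, then $\psi/z=-\sum_j\psi_j(1+y+\hdots+y^{j-1})$, and so $\|\psi/z\|_{\mathscr{A}}\leq\|\psi\|_{\mathscr{A}}$. The norm of $\mathscr{A}$ controls every $C^k$-norm on $[0,1]$.

Let $\mathscr{X}_i=\{\psi\in\mathscr{X}:\psi_i=0\}$ for $i\in\{0,1\}$, and let $\Pi\psi=\psi-\psi_1y$. The model operator is
\[\mathscr{L}\psi=2\eta\,yz\,\psi''-y\,\psi'.\]

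\begin{lemma}
\label{linear}
The following maps are isomorphisms. Their norms and the norms of their inverses are bounded independently of $\eta$.
\begin{align*}
\mathscr{Y}&\to\mathscr{A},&\psi&\mapsto\eta z\psi'-\psi,\\
\mathscr{X}_0\times\mathbb{R}&\to\mathscr{A},&(\psi,\varepsilon)&\mapsto\mathscr{L}\psi-\varepsilon,\\
\mathscr{X}&\to\mathscr{A},&\psi&\mapsto(\mathscr{L}-1)\psi,\\
\mathscr{X}_1&\to\Pi\mathscr{A},&\psi&\mapsto\Pi(\mathscr{L}+1)\psi.
\end{align*}
\end{lemma}

\textbf{Proof.}
The first map sends $y^j$ to $-(1+\eta j)\,y^j+\eta j\,y^{j-1}$. Moreover,
\[\mathscr{L}y^j=-(j+d_j)\,y^j+d_j\,y^{j-1},\qquad d_j=2\eta\,j(j-1).\]
In the second map, we regard $\varepsilon$ as the coefficient of $y^0$. Then each map has the form $M_0+M_1$, where $M_0$ is diagonal and $M_1$ lowers the degree by one. The diagonal entries in the last case are $-(j-1)(1+2\eta j)$ with $j\neq1$.

In all four cases, the absolute value of the $j$-th entry of $M_0$ is uniformly comparable to the weight of the domain. It is also at least as large as the corresponding entry of $M_1$. Thus $M_0$ is a uniform isomorphism and $\|M_1M_0^{-1}\|\leq\frac14$. The Neumann series gives the claim. \\

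Our unknown is
\[\mathbf{u}=(x,\alpha,\beta_*,\varepsilon,\varphi,\omega)\in\mathbb{R}\times\mathscr{Y}\times\mathscr{X}_0\times\mathbb{R}\times\mathscr{X}\times\mathscr{X}_1.\]
We put $\beta=\beta_*-\alpha_0/(1+\eta^2\alpha_0)$ and
\begin{equation}
\label{scaling}
\begin{gathered}
A=1+\eta^2z\alpha,\qquad B=1+\eta^2z\beta,\qquad p=y+\eta^2yz\varphi,\\
w=tu,\qquad u=1+\eta xy+\eta^2\omega.
\end{gathered}
\end{equation}
Then (\ref{boundary}) holds, and $S=1+\eta^2z\varphi$ and $Q=1-\eta^2y\varphi$.

We restrict $\mathbf{u}$ to the unit ball around the point
\[\mathbf{u}_0=(4,12,0,0,-4,-16).\]
Until the end of the proof of Proposition \ref{existence}, $O(\eta^k)$ denotes a map from this ball to $\mathscr{A}$ or $\mathbb{R}$ whose norm and Lipschitz constant are at most $C\eta^k$. The reciprocals and logarithms of $B$ and $u$ are defined in $\mathscr{X}$ by their power series.

\begin{lemma}
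\label{expansion}
We have
\begin{align}
\frac{E_1}{2\eta yz}&=\eta z\alpha'-\alpha+3x+O(\eta),\label{G1}\\
\frac{E_2}{2\eta z}-\varepsilon&=\mathscr{L}\beta_*-\varepsilon+O(\eta),\label{G2}\\
\frac{E_3}{2\eta yz}&=(\mathscr{L}-1)\varphi+\beta_*-\alpha_0+2x+O(\eta),\label{G3}\\
\frac{\Pi E_4}{2\eta t}&=\Pi(\mathscr{L}+1)\omega+4x+O(\eta),\label{G4}\\
\frac{E_4'(0)}{\eta^2t}&=24x-4x^2+8\varphi_0+24\omega_2+O(\eta).\label{G5}
\end{align}
\end{lemma}

\textbf{Proof.}
The functions $A$, $B$, $S$, $Q$, and $p'$ are of the form $1+O(\eta^2)$. In addition, $wQ^2-w(0)=O(\eta^2)$ and $(\log u)'=\eta x+O(\eta^2)$. It follows that
\[D=8-(2m+16)y+O(\eta^2).\]
If $\psi$ is bounded and Lipschitz as a map into $\mathscr{X}$, then (\ref{derivatives}) gives
\begin{equation}
\label{operator}
\mathscr{D}\psi=2m\,\mathscr{L}\psi+(8-16y)\,\psi'+O(\eta).
\end{equation}

\textit{The first equation.} Dividing term by term, we obtain
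\[\frac{E_1}{yz}=2\eta^2z\alpha'-2\eta\alpha+6\eta x+O(\eta^2),\]
which is (\ref{G1}).

\textit{The second equation.} The expression $E_2$ vanishes for $g_J$. By (\ref{operator}), we have $\mathscr{D}\log B=2\eta\,\mathscr{L}(z\beta)+O(\eta^2)$. The only other deviation from $g_J$ that carries a factor $m$ is $-2my(B-1)/z=-2\eta y\beta$. Since $\mathscr{L}(z\beta)=z\mathscr{L}\beta+y\beta+O(\eta)$, we conclude that
\[yzE_2=2\eta\,yz^2\,\mathscr{L}\beta_*+O(\eta^2).\]
By Lemma \ref{vanishing}, the error term is divisible by $yz^2$. Division by $y$ and by $z$ is bounded in $\mathscr{A}$, so (\ref{G2}) follows.

\textit{The third equation.} The four terms in $E_3$ are, up to errors $O(\eta^2)$,
\begin{gather*}
8-(2m+16)y+2\eta\,\mathscr{L}(yz\varphi),\qquad4\eta xyz-4(1-2y),\\
2my+2\eta y\,(z\beta-y\varphi),\qquad-4(1-2y).
\end{gather*}
Using $\mathscr{L}(yz\varphi)=yz\mathscr{L}\varphi-y(1-2y)\varphi+O(\eta)$, we find
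\[E_3=2\eta\,yz\,\big((\mathscr{L}-1)\varphi+\beta+2x\big)+O(\eta^2).\]
The error term is divisible by $yz$, and $\beta=\beta_*-\alpha_0+O(\eta^2)$. This proves (\ref{G3}).

\textit{The fourth equation.} Here we need one more order. For $g_J$, the quantities $\lambda$ and $Z$ equal $\lambda_J=m+12-6t$ and $Z_J=m+4$. They satisfy $tZ_J=2-6t$ and $4/t=2\lambda_J-2tZ_J$. Consequently,
\begin{align*}
\frac{E_4}{t}&=\mathscr{D}u+2\lambda_J(u-1)-(4-12t)(u^2-1)\\
&\quad-\frac{4yzA\,u'^2}{u}+2(\lambda-\lambda_J)\,u-2t\,(Z-Z_J)\,u^2.
\end{align*}
In the first line, the coefficient of $\eta xy$ is
\begin{equation}
\label{cancellation}
-(2m+16)+(2m+24-12t)-(8-24t)=12t.
\end{equation}
By (\ref{operator}), the first line therefore equals
\[8\eta x+24\eta^2xy-4\eta^2x^2y^2+\eta^2\big(2m(\mathscr{L}+1)\omega+(8-16y)\omega'+16\omega\big)+O(\eta^3).\]
For the second line, note that $\lambda-\lambda_J=O(\eta^2)$ is independent of $y$, and that $Z-Z_J=-2\eta y\varphi+O(\eta^2)$. So the second line equals
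\[-4\eta^2x^2yz+2(\lambda-\lambda_J)+8\eta^2y\varphi+O(\eta^3).\]
Adding the two lines, we arrive at
\begin{align*}
\frac{E_4}{t}&=2\eta\,\big((\mathscr{L}+1)\omega+4x\big)+2(\lambda-\lambda_J)\\
&\quad+\eta^2\big((24x-4x^2+8\varphi)\,y+(8-16y)\omega'+16\omega\big)+O(\eta^3).
\end{align*}
This implies (\ref{G4}). Since $\omega_1=0$, the coefficient of $y$ in $(\mathscr{L}+1)\omega$ is $4\eta\omega_2$, and the coefficient of $y$ in $(8-16y)\omega'+16\omega$ is $16\omega_2$. This gives (\ref{G5}). \\

\begin{proposition}
\label{existence}
For all sufficiently large $n$, there exists $\mathbf{u}$ with $\|\mathbf{u}-\mathbf{u}_0\|\leq C\eta$ such that the metric defined by (\ref{ansatz}) and (\ref{scaling}) satisfies $\Ric=\lambda g$.
\end{proposition}

\textbf{Proof.}
Let $G(\mathbf{u})\in\mathscr{A}^3\times\Pi\mathscr{A}\times\mathbb{R}$ be the collection of the left hand sides of (\ref{G1})--(\ref{G5}). Let $G_0(\mathbf{u})$ be the collection of the right hand sides without their error terms. Then $G=G_0+O(\eta)$, and substitution shows that $G_0(\mathbf{u}_0)=0$.

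We claim that the differential $\Lambda$ of $G_0$ at $\mathbf{u}_0$ has a uniformly bounded inverse. Consider the equation $\Lambda\dot{\mathbf{u}}=\mathbf{f}$. For a given value of $\dot x$, Lemma \ref{linear} allows us to solve the first four components in turn. The solution is
\[(\dot\alpha,\dot\beta_*,\dot\varepsilon,\dot\varphi,\dot\omega)=\dot x\,(3,0,0,-1,-4)+R\mathbf{f},\]
where $R$ is a linear operator with $\|R\|\leq C$. The left hand side of the fifth component then becomes $(24-32-8)\,\dot x=-16\,\dot x$, plus a uniformly bounded linear function of $\mathbf{f}$. This determines $\dot x$ and proves the claim.

The only nonlinear term in $G_0$ is $-4x^2$. Hence, if $C_1$ is a large constant and $\eta$ is small, the map $\mathbf{u}\mapsto\mathbf{u}-\Lambda^{-1}G(\mathbf{u})$ is a contraction of the closed ball of radius $C_1\eta$ around $\mathbf{u}_0$. At its fixed point, we have $E_1=E_3=E_4=0$ and $E_2=2\eta\varepsilon z$. Moreover, $|w'|\leq C\eta w$ on $[0,1]$. By Lemma \ref{bianchi}, the metric is Einstein. \\

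\begin{remark}
The limiting system $G_0=0$ reduces to the quadratic equation $16x-4x^2=0$. The root $x=0$ belongs to Jensen's metric, and the root $x=4$ belongs to the new one. The two metrics are so close because the terms of order $m$ and of order $1$ both cancel in (\ref{cancellation}).
\end{remark}

Let $g$ be the metric from Proposition \ref{existence}. It remains to estimate its curvature. With respect to $h_0$, the Hessian of $y$ on $\mathbb{HP}^n$ has the eigenvalue $2-4y$ on a subspace $\mathscr{E}$ of dimension $4$, and the eigenvalue $-2y$ on its orthogonal complement. For $0<y<1$, the space $\mathscr{E}$ is the kernel of $\check g$. For $y=1$ the two eigenvalues agree, and we let $\mathscr{E}$ be any subspace of dimension $4$. The orthogonal complement of $\mathscr{E}$ is the same for $h$ and $h_0$. Define
\[\Theta=\text{\rm id}-\nabla^2_{h_0}y=\begin{cases}4y-1&\text{on $\mathscr{E}$,}\\1+2y&\text{on $\mathscr{E}^\perp$.}\end{cases}\]
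Let $\mathscr{V}$ be the tangent space to the Hopf fiber. We identify $\mathscr{H}=\ker\theta$ with the tangent space of $\mathbb{HP}^n$. Every bivector splits as $\Xi=\Xi_0+\Xi_1+\Xi_2$, where $\Xi_0\in\Lambda^2\mathscr{H}$, $\Xi_1\in\mathscr{H}\otimes\mathscr{V}$, and $\Xi_2\in\Lambda^2\mathscr{V}$. The next estimate is of the kind used for connection metrics with small fibers in \cite{CDR}.

\begin{proposition}
\label{curvature}
For all unit vectors $X\in\mathscr{H}$ and $U\in\mathscr{V}$, we have
\begin{equation}
\label{mixed}
\big|K(X\wedge U)-2\eta\,\langle\Theta X,X\rangle\big|\leq C\eta^2.
\end{equation}
For every two-plane $\Xi$, we have
\begin{equation}
\label{lower}
K(\Xi)\geq\frac12\,|\Xi_0|^2+|\Xi_2|^2+2\eta\,\langle(\Theta\otimes\text{\rm id})\,\Xi_1,\Xi_1\rangle-C\eta^2.
\end{equation}
\end{proposition}

\textbf{Proof.}
After applying an element of $\Sp(n)$, we may assume that the given point and two-plane lie in $\mathbb{H}\oplus\mathbb{H}^3$. The unit sphere of this subspace is the fixed point set of $\Sp(n-3)$, so it is totally geodesic. Its induced metric has the form (\ref{ansatz}), with the same functions $A,B,w,p$. Thus we can work on $S^{15}$, and no constant will depend on the dimension.

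By (\ref{difference}) and (\ref{scaling}), the differences $h-h_0$ and $\theta-\theta_0$ are $O(\eta^2)$ in $C^2$. The radius $r=\sqrt w$ of the fibers satisfies
\[\log r=\tfrac12\log t+2\eta y+O(\eta^2)\]
in $C^2$, since $x=4+O(\eta)$. Let $\Phi=\frac12(d\theta+\theta\wedge\theta)$. For the Hopf connection, this form is parallel, and its three components are the local K\"ahler forms of $\mathbb{HP}^3$, up to sign. Hence $\Phi$ agrees with these forms up to $O(\eta^2)$, and its covariant derivative is $O(\eta^2)$.

Let $\mathbf{A}$ and $\mathbf{T}$ be the O'Neill tensors of the Riemannian submersion $(S^{15},g)\to(\mathbb{HP}^3,h)$. They are given by
\[\theta(\mathbf{A}_XY)=-\Phi(X,Y),\qquad\mathbf{T}_UV=-\langle U,V\rangle\,\nabla\log r.\]
So $\mathbf{A}=O(\eta^{1/2})$ and $\mathbf{T}=O(\eta)$. The horizontal derivatives of $\mathbf{A}$ that enter O'Neill's formulas are of the form $r\,\nabla\Phi+dr\otimes\Phi=O(\eta^{3/2})$. The vertical derivatives of $\mathbf{A}$ are bounded, since for basic fields $X,Y$ the field $\mathbf{A}_XY$ is a Killing field of constant length $r\,|\Phi(X,Y)|$ on a sphere of radius $r$. The vertical derivatives of $\mathbf{T}$ that enter the formulas are bounded by $C\,|\mathbf{A}|\,|\nabla\log r|$.

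We apply O'Neill's formulas (\cite{Besse}, 9.28 and 9.29). For $X,Y,\tilde X\in\mathscr{H}$ and $U,V,\tilde U\in\mathscr{V}$, they give
\begin{align*}
R(X,Y,X,Y)&=R_h(X,Y,X,Y)-3\,|\mathbf{A}_XY|^2\geq(1-C\eta)\,|X\wedge Y|^2,\\
R(U,V,U,V)&=\frac{1-|\nabla r|^2}{r^2}\,|U\wedge V|^2\geq\frac{1}{3\eta}\,|U\wedge V|^2,\\
R(X,U,X,U)&=|\mathbf{A}_XU|^2-\frac{(\nabla^2r)(X,X)}{r}\,|U|^2.
\end{align*}
For unit vectors, they also give
\[|R(X,Y,U,V)|\leq C,\qquad|R(X,Y,\tilde X,U)|+|R(U,V,\tilde U,X)|\leq C\eta^{3/2}.\]
For unit vectors $X$ and $U$, we have $|\mathbf{A}_XU|^2=2\eta+O(\eta^2)$. Moreover, $r^{-1}\nabla^2r=2\eta\,\nabla^2_{h_0}y+O(\eta^2)$. This proves (\ref{mixed}).

Define a symmetric bilinear form $\Sigma$ on $\mathscr{H}\otimes\mathscr{V}$ by
\[\Sigma(X\otimes U,Y\otimes V)=\tfrac12\,\big(R(X,U,Y,V)+R(Y,U,X,V)\big).\]
This expression is symmetric in $X,Y$ and in $U,V$. So polarization of (\ref{mixed}) shows that $\Sigma=2\eta\,\Theta\otimes\text{\rm id}+O(\eta^2)$. By the first Bianchi identity,
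\[R(X,U,Y,V)=\Sigma(X\otimes U,Y\otimes V)+\tfrac12\,R(X,Y,U,V).\]
Now write $\Xi=(X+U)\wedge(Y+V)$. Then $\Xi_0=X\wedge Y$, $\Xi_1=X\otimes V-Y\otimes U$, and $\Xi_2=U\wedge V$. We obtain
\begin{align*}
K(\Xi)&=R(\Xi_0,\Xi_0)+R(\Xi_2,\Xi_2)+\Sigma(\Xi_1,\Xi_1)\\
&\quad+3\,R(\Xi_0,\Xi_2)+2\,R(\Xi_0+\Xi_2,\Xi_1).
\end{align*}
The absolute value of the second line is at most
\[C\,|\Xi_0|\,|\Xi_2|+C\eta^{3/2}\,(|\Xi_0|+|\Xi_2|)\leq\tfrac14\,|\Xi_0|^2+C\,|\Xi_2|^2+C\eta^3.\]
For small $\eta$, the first two terms on the right are absorbed by $R(\Xi_0,\Xi_0)$ and $R(\Xi_2,\Xi_2)$. This proves (\ref{lower}). \\

We can now verify the three statements of Theorem \ref{main}. Note that $2\eta=\frac{1}{2n}+O(n^{-2})$. Statement (i) follows from (\ref{difference}), (\ref{scaling}), and the definition of $\lambda$.

We have $\Theta\geq-1$ on $\mathscr{E}$ and $\Theta\geq1$ on $\mathscr{E}^\perp$. Since $|\Xi|=1$, the inequality (\ref{lower}) implies
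\[K(\Xi)\geq2\eta\,(1-2\,|\Xi_{\mathscr{E}\wedge\mathscr{V}}|^2)-C\eta^2,\]
which is (ii).

If $y\geq\frac13$, then $\Theta\geq\frac13$, and (\ref{lower}) gives $K\geq\frac23\eta-C\eta^2>0$. If $y=0$, then (\ref{mixed}) gives $K(X\wedge U)\leq-2\eta+C\eta^2$ for unit vectors $X\in\mathscr{E}$ and $U\in\mathscr{V}$. Thus (iii) holds, and Theorem \ref{main} is proved.

\section{Proof of Corollary \ref{consequence}}

Let $g$ be the metric of Theorem \ref{main}. By (iii), its sectional curvature is positive at some points and takes negative values at others. Therefore, $g$ is not homogeneous, and not even locally homogeneous.

Let $e_0,\hdots,e_9$ be orthonormal vectors, and extend them to an orthonormal basis $e_0,\hdots,e_{4n+2}$. Let $X$ and $U$ be the projections of $e_0$ to $\mathscr{E}$ and $\mathscr{V}$. Summing over the whole basis, we find
\[\sum_{i=1}^9|(e_0\wedge e_i)_{\mathscr{E}\wedge\mathscr{V}}|^2\leq\sum_{i=0}^{4n+2}|(e_0\wedge e_i)_{\mathscr{E}\wedge\mathscr{V}}|^2=3\,|X|^2+4\,|U|^2\leq4.\]
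By (ii), it follows that
\[\sum_{i=1}^9K(e_0\wedge e_i)\geq\frac{9-8}{2n}-\frac{9C}{n^2}>0\]
for large $n$. Hence $\Ric_9>0$.

Statement (ii) also gives $K\geq-\frac{1}{2n}-\frac{C}{n^2}\geq-\frac1n$ for large $n$. Finally, we rescale $g$ so that its Einstein constant becomes $4n+2$. By (i), this multiplies all sectional curvatures by a positive number less than $1$, so the inequalities are preserved. Corollary \ref{consequence} follows.

\begin{remark}
These metrics do not satisfy $\Ric_7>0$. At a point with $y=0$, take $e_0\in\mathscr{V}$, four orthonormal vectors in $\mathscr{E}$, and three in $\mathscr{H}\cap\mathscr{E}^\perp$. By (\ref{mixed}), the seven sectional curvatures add up to $-2\eta+O(\eta^2)$.
\end{remark}

\end{document}
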